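# The orientable Lagrangian submanifolds of ℂ³

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which closed orientable 3-manifolds admit a Lagrangian embedding into $\mathbb C^3$. They are the products of a circle with a surface, and the manifolds with an $S^1\times S^2$ summand. In particular, $T^3\#T^3$ and connected sums of hyperbolic 3-manifolds do not embed. The proof combines a surgery that separates the summands of a Lagrangian connected sum with a quantization theorem for holomorphic curves in cotangent bundles of aspherical 3-manifolds.

## 1. Introduction

**Theorem A.** *A closed connected orientable 3-manifold $L$ admits a Lagrangian embedding into $\mathbb C^3$ if and only if it is diffeomorphic either to $S^1\times\Sigma$, for a closed orientable surface $\Sigma$, or to $N\#(S^1\times S^2)$, for a closed orientable 3-manifold $N$.*

### What was known

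The embeddings of $S^1\times\Sigma$ are classical. Ekholm, Eliashberg, Murphy and Smith embedded every $N\#(S^1\times S^2)$ [EEMS, Cor. 1.5].

In the other direction, Gromov showed that $b_1(L)>0$ [Gr], and Viterbo and Eliashberg excluded negatively curved manifolds [EGH, Thm. 1.7.5]. Fukaya and Irie proved that a *prime* orientable Lagrangian in $\mathbb C^3$ is a product $S^1\times\Sigma$ [Fu], [Ir, Cor. 3.6]. Evans–Kędra and Damian obtained the same conclusion for *monotone* Lagrangians [EK, Da].

More recently, Li proved that a spin Lagrangian in $\mathbb C^n$ with $\pi_2=0$ has nonzero Maslov class [Li1]. He also excluded nontrivial connected sums of spin aspherical manifolds in *even* dimensions [Li2]. Both papers record the three-dimensional connected sum problem as wide open. It goes back to [Fu, Problem 11.1], [EK, Question 5] and [Sm, Question 2.1].

### What is new

We settle all remaining cases.

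**Theorem 1.1.** *A closed connected orientable Lagrangian in $\mathbb C^3$ with no $S^1\times S^2$ summand is prime.*

Theorem A follows from this, the Fukaya–Irie theorem and the constructions above. By [Ir, Cor. 3.5], an aspherical orientable Lagrangian in $\mathbb C^3$ has nonzero Maslov class. So we also sharpen the main theorem of [Li1] in dimension three.

**Corollary 1.2.** *A closed orientable Lagrangian in $\mathbb C^3$ with zero Maslov class contains a non-separating embedded 2-sphere.*

### Method

Suppose $L=M_1\#\cdots\#M_k$. We deform the symplectic form on $\mathbb C^3\setminus L$ by a small multiple of the linking class of $L$. After such a deformation a squared Dehn twist becomes trivial; this is Seidel's *fragility* [Se]. It lets us replace a neighbourhood of $L$ by a manifold containing the $M_i$ disjointly (§4). The surgery was suggested by the twistor spaces of Fine and Panov [FP]. Spherical summands are removed by a version of the conifold transition [STY].

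The resulting manifold is standard at infinity, has $c_1=0$, and has a nontrivial intersection pairing. If it were symplectic, this would contradict the Eliashberg–Floer–McDuff argument [Mc]. However, its 2-form is not closed near the aspherical $M_i$, so the areas of holomorphic curves could grow without bound in a family. The quantization theorem (§§2–3) prevents this, and the argument then goes through (§5).

Theorem 1.1 uses geometrization, Gromov compactness, classical transversality and crepant resolutions. Virtual techniques enter Theorem A only through the Fukaya–Irie theorem.

Cotangent bundles carry $\omega=d\lambda$, where $\lambda=p\,dq$. Homology has real coefficients unless stated otherwise.

## 2. The quantization theorem

Let $M$ be a closed connected oriented 3-manifold, and let $U\subset T^*M$ be an open disc bundle. A *Thom form* is a closed 3-form $\Theta$, compactly supported in $U$, whose integral over a fibre is a nonzero integer.

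Let $K\subset U$ be a bundle of closed discs whose interior contains the zero section and $\operatorname{supp}\Theta$. By the Thom isomorphism, $H_2(U,U\setminus K;\mathbb Z)=0$, and $H_3(U,U\setminus K;\mathbb Z)$ is generated by a fibre. Hence a proper smooth map $u$ from an oriented surface to $U$ bounds a relative 3-chain $Y$, and
$$h(u)=\int_Y\Theta\in\mathbb R/\mathbb Z$$
is independent of $Y$ and $K$. This is a differential character in the sense of [CS].

**Theorem B.** *Let $M$ be aspherical and let $A>0$. There are an $\omega$-tame almost complex structure $J$ on $T^*M$, a Thom form on $U$, and $c\in(0,1)$, such that $h(u)\ne c \pmod{\mathbb Z}$ for every proper $J$-holomorphic curve $u$ in $U$ with $\int u^*\omega\le A$.*

The curves may be disconnected and of any genus. We use three reductions.

1. By dilating the fibres and changing $A$, we may assume that $U$ contains any given bounded set.
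2. It suffices to define $J$ near the compact set on which it is used, since tame structures extend.
3. The Thom form may be constructed on a finite cover. Its sum over the sheets is a Thom form downstairs, and $h(u)$ is then the value upstairs on the full preimage of $u$.

### Flat, Nil and Sol manifolds

Pass to a finite cover which is the quotient of the corresponding Lie group by a lattice. Let $e_j$ be the standard left-invariant coframe, and write $\lambda=\sum p_je_j$.

For small $\epsilon>0$ we define an isometry-invariant $J$, which therefore descends to $T^*M$. We also define a map $P$ from a neighbourhood of the zero section onto $[-1,1]^3$. It is a diffeomorphism on each fibre, and $|dP_j|\le2\sqrt\epsilon$ in the metric defined by $\omega$ and $J$.

- **Flat.** Take the $(1,0)$-forms $dp_j+i\epsilon e_j$, and $P=p$.
- **Nil.** Here $\omega=\sum dp_j\wedge e_j+p_3\,e_1\wedge e_2$. Take the $(1,0)$-forms $dp_1+i\epsilon e_1$, $dp_2+i\epsilon e_2$ and $dp_3+i\epsilon^5e_3$, and $P=(p_1,p_2,p_3/\epsilon^2)$. On $|p_3|\le\epsilon^2$, the last term of $\omega$ has norm $O(\epsilon)$.
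- **Sol.** Here $\omega=\sum\pi_j\wedge e_j$, with $\pi_1=dp_1+p_1e_3$, $\pi_2=dp_2-p_2e_3$ and $\pi_3=dp_3$. Choose an increasing diffeomorphism $\phi$ of $[-1,1]$ with $|x\phi'(x)|\le\epsilon$, and put $P=(\phi(p_1),\phi(p_2),p_3)$. Take the $(1,0)$-forms $\pi_j+i\epsilon_je_j$, with $\epsilon_3=\epsilon$ and $\epsilon_1=\epsilon_2=\epsilon/\max(\phi')^2$.

Let $\Theta$ be the pullback under $P$ of a fixed bump form of integral one. The surface $P\circ u$ has area $O(\epsilon A)$. In the open cube it is the boundary of an integer-valued function of total variation $O(\epsilon A)$. By the relative isoperimetric inequality, this function is $L^1$-close to an integer constant. So $h(u)$ is close to zero, and we take $c=1/2$.

## 3. Proof of Theorem B in the remaining cases

We construct almost complex structures for which $h(u)$ is approximately minus the holonomy of any slice of $u$. We then find a slice that is approximately a union of geodesics.

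### 3.1. The Sasaki structure

Let $g$ be a metric on $M$ and $e_j$ an oriented local orthonormal coframe. Write $\lambda=\sum p_je_j$, and let $Dp_j$ be the covariant differentials. Off the zero section put
$$r=|p|=e^{-t},\qquad \hat p=p/r,\qquad v_j=Dp_j/r,\qquad \alpha=\lambda/r.$$
Let $J_g$ be the almost complex structure with $(1,0)$-forms $v_j+ie_j$. Lengths are measured in the metric $\sum(v_j^2+e_j^2)$. Inequalities between 2-forms are understood on complex lines.

The forms $a_j=v_j\wedge e_j$ are nonnegative, and $a=\sum a_j$ is the area form. Moreover,
$$|\xi\wedge\xi'|\le\sqrt{a_ja_k}\qquad\text{for }\xi\in\{v_j,e_j\},\ \xi'\in\{v_k,e_k\}.\tag{1}$$
In a frame with $\hat p=(1,0,0)$, we have $\alpha\wedge dt=a_1$ and $d\alpha=a_2+a_3$. So both forms are nonnegative.

The plane bundle $\hat p^\perp$ has a connection induced by the Levi-Civita connection. If $R_{jk}$ are the curvature forms of $g$, its curvature is
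$$\Omega=\sum_{\rm cyclic}\hat p_1\,(v_2\wedge v_3+R_{23}).\tag{2}$$
We write $\operatorname{hol}(\gamma)\in\mathbb R/\mathbb Z$ for its holonomy, so that $\operatorname{hol}(\partial S)=\frac1{2\pi}\int_S\Omega$.

Where $g$ is hyperbolic, $R_{23}=-e_2\wedge e_3$. The bracket in (2) is then the real part of $(v_2+ie_2)\wedge(v_3+ie_3)$. Hence $\Omega$ vanishes on complex lines there.

### 3.2. A sequence of metrics

By geometrization [AFW, Ch. 1], each remaining $M$ can be cut along a finite, possibly empty, family of tori and one-sided Klein bottles into pieces of two kinds. A piece is either hyperbolic of finite volume, or Seifert fibred over a hyperbolic orbifold of finite area. Seifert fibres do not match across a cutting surface.

Truncate all cusps, and call the union of the truncated pieces the *thick part*. Rebuild $M$ by attaching *necks* $T^2\times[0,2n]$ by affine maps. Let $z$ be the coordinate on $[0,2n]$. At a Klein bottle, the neck is the quotient of such a product by an affine involution reversing $z$.

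On each neck choose linear coordinates $\theta_1,\theta_2$ such that:

- the axes are orthogonal for the cusp metric of each adjacent hyperbolic piece;
- the period-one generator of the fibre of each adjacent Seifert piece is one of $\pm\partial_{\theta_i}$.

This is possible because two inner products can be simultaneously diagonalized. At a Klein bottle we choose the coordinates so that the involution permutes the $\pm d\theta_i$.

On each Seifert piece choose a connection form $\vartheta$ that equals the corresponding $d\theta_i$ near each end. It may be defined only up to sign. All constructions below are made invariant under these sign changes and involutions.

Let $\rho=\min(z,2n-z)$ on the necks, and $\rho=0$ on the thick part. A *region* is a truncated piece together with the adjacent parts $\{\rho\le n-1\}$ of its necks. Define $g_n$ to be the hyperbolic metric on hyperbolic regions, and $g_{\rm base}+e^{-2n}\vartheta^2$ on Seifert regions. Interpolate on $\{\rho\ge n-1\}$ so that on each neck
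$$g_n=dz^2+f_1(z)^2d\theta_1^2+f_2(z)^2d\theta_2^2,\qquad f_i\le Ce^{-\rho},$$
with $\kappa_i=f_i'/f_i$ and $\kappa_i'$ uniformly bounded. Constants $C$ are always independent of $n$.

On necks we use the coframe $e_i=f_id\theta_i$ ($i=1,2$), $e_3=dz$. The only nonzero connection forms are $\pm\kappa_ie_i$, and
$$Dp_i=dp_i+\kappa_ip_3e_i,\qquad Dp_3=dp_3-\sum_{i=1,2}\kappa_ip_ie_i.\tag{3}$$
Put $e_h=(e_1,e_2)$, $\hat p_h=(\hat p_1,\hat p_2)$ and $a_h=a_1+a_2$.

On Seifert regions, the index $0$ denotes the fibre direction, so $e_0=e^{-n}\vartheta$. There the connection and curvature of $g_n$ differ by $O(e^{-n})$ from those pulled back from the base.

### 3.3. A sequence of symplectic forms

We choose the symplectic form so that crossing a neck has bounded cost, while winding around its small tori remains expensive. Put
$$\psi(x)=\sum_{j=1}^n j^{-3}\arctan(e^jx).$$
This function is odd, and $0<\psi'\le Ce^n$. For $|x|\le r=e^{-t}\le1$, we have
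$$|\psi(x)|\le C(1+t)^{-2},\qquad\text{and}\qquad r\psi'(x)\ge C^{-1}(1+t)^{-3}\ \text{ if }t\le n-1.\tag{4}$$

Define a 1-form $\beta$ as follows. Over the thick part it is $0$ on hyperbolic pieces and $\psi(p_0)\vartheta$ on Seifert pieces. Over a neck it is $\sum_{i=1,2}\chi_i(z)\psi(p_i)\,d\theta_i$. The fixed cutoff $\chi_i$ equals one on $\{\rho\ge1\}$. It vanishes near each end, except that it remains one at an end where $\partial_{\theta_i}$ is the Seifert fibre.

Let $\tilde\rho$ be a smooth 1-Lipschitz function with $|\tilde\rho-\rho|\le1$. Put
$$w=(1+t+\tilde\rho^2/4)^{-1},\qquad \lambda_n=w\alpha+\varepsilon\beta.$$

**Lemma 3.1.** *For a small $\varepsilon>0$ independent of $n$, the form $d\lambda_n$ tames $J_{g_n}$ on $\{0<r\le1\}$. For $1\le T\le n-1$, on $\{0\le t\le T\}$ we have*
$$C\,d\lambda_n\ge w^2a+T^{-3}e^\rho a_h+T^{-3}e^na_0.\tag{5}$$
*The second term is included on $\{\rho\ge1\}$, and the third on Seifert regions.*

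*Proof.* Write $d_Mw$ for the derivative of $w$ in the base directions. Then $|d_Mw|\le w^{3/2}$, and
$$d(w\alpha)=w^2\alpha\wedge dt+w\,d\alpha+d_Mw\wedge\alpha.$$
By (1), the last term is at most half the sum of the first two in absolute value. Hence $d(w\alpha)\ge\frac12w^2a$.

On a neck, (3) gives the exact identity
$$d(\psi(p_i)\,d\theta_i)=r\psi'(p_i)f_i^{-1}a_i.$$
On a Seifert piece, $Dp_0=dp_0+O(e^{-n}r)$. So (1) gives
$$d\psi(p_0)\wedge\vartheta\ge\tfrac12r\psi'(p_0)e^na_0-Cr\psi'(p_0)e^{-n}a.$$
The negative term here and the remaining terms $\psi\,d\vartheta$ and $\chi_i'\psi\,dz\wedge d\theta_i$ occur only on $\{\rho\le1\}$. There they are bounded by $C(1+t)^{-2}a\le Cw^2a$. They are absorbed for small $\varepsilon$, and (4) gives (5). ∎

The form $\lambda_n$ vanishes on vertical vectors. Hence $\lambda_n=\Phi_n^*\lambda$ for a fibre-preserving map $\Phi_n:\{r\le1\}\to T^*M$. This map is continuous, fixes the zero section and is smooth elsewhere.

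Tameness, applied to a vertical vector $\xi\neq0$, says that $\langle\partial_\xi\Phi_n,\xi\rangle>0$. So $\Phi_n$ is strictly monotone on each fibre, and therefore injective. It is a homeomorphism onto a neighbourhood of the zero section, and a symplectic embedding for $d\lambda_n$ away from the zero section.

Identify the necks with fixed necks $T^2\times[0,1]_y$ so that $|dz/dy|\le C(1+\rho^2)$. Since $w\le C(1+\rho^2)^{-1}$, the images of all the $\Phi_n$ lie in one bounded set. We may assume that $U$ contains its closure.

Let $J_n$ be a tame extension of the pushforward of $J_{g_n}$ from $\{0\le t\le n\}$. From now on we suppress $\Phi_n$.

Pull everything back to a finite cover in which all necks are products and all Seifert pieces are principal circle bundles over surfaces. Such a cover exists by [DLW, Prop. 4.2]. There define
$$\Theta_n=\tfrac1{2\pi}\,d(\chi(t)\Omega),$$
where $\chi=1$ for $t\le1$ and $\chi=0$ for $t\ge2$. Its fibre integral is $\pm2$. Let $h_n$ be the associated function.

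**Proposition 3.2.** *There is a countable set $\mathcal H\subset\mathbb R/\mathbb Z$ with the following property. If $u_n$ are proper $J_n$-curves in $U$ of uniformly bounded area and $h_n(u_n)\to h_\infty$, then $h_\infty\in\mathcal H$.*

This implies Theorem B. Choose $c\in(0,1)$ outside $\mathcal H$. Then the triple $(J_n,\Theta_n,c)$ works for some $n$.

### 3.4. Proof of Proposition 3.2

For a regular value $t$, let $\gamma_t$ be the slice of $u_n$ at level $t$, oriented as the boundary of the inner part. Then $\alpha\ge0$ along $\gamma_t$. We repeatedly use the coarea formulas
$$\int dt\int_{\gamma_t}\xi=\int_{u_n}\xi\wedge dt,\qquad \int dt\int_{\gamma_t}|\xi|=\int_{u_n}|\xi\wedge dt|.$$
Whenever parameters $T$ and $Z$ are fixed, $n$ is taken large compared with them.

**Step 1: the holonomy is asymptotically constant.** Fix $T$. By (5), the part of $u_n$ in $\{0\le t\le T\}$ has $\int a=O(n^4)$.

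On hyperbolic regions, $\Omega$ vanishes on $u_n$. On Seifert regions, (2) gives $|\Omega|\le C\sqrt{a_0a}+Ce^{-n}a$. On $\{\rho\ge n-1\}$, each $R_{jk}$ is a bounded multiple of $e_j\wedge e_k$, so $|\Omega|\le C\sqrt{a_ha}$.

By (5) and Cauchy–Schwarz, $\int_{0\le t\le T}|\Omega|\to0$. For $t<1$, Stokes' theorem gives $h_n(u_n)=\frac1{2\pi}\int\chi\Omega-\operatorname{hol}(\gamma_t)$, where the integral is over the inner part. Hence
$$\operatorname{hol}(\gamma_t)\longrightarrow-h_\infty\quad\text{uniformly for regular }t\in(0,T].\tag{6}$$

**Step 2: slices deep in the necks.** Let $\sigma$ be the function $e^{\rho/4}\hat p_3$, truncated to the interval $[-1,1]$. For $Z\ge1$ put
$$E_Z(t)=\int_{\gamma_t\cap\{\rho\ge Z\}}\Big(|d\hat p|+|e_h|+|d\sigma|+\big(|dz|-\sigma\,dz\big)\Big).$$
Every 2-form in the variables $p$ is a sum of terms containing $dp_1$ or $dp_2$. Thus (1) and (3) give
$$|d\hat p\wedge dt|+|e_h\wedge dt|\le C\sqrt{a_ha},\qquad dz\wedge dt=\hat p_3a_3+O(\sqrt{a_ha}).$$
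Also, $|\hat p_3|\le e^{-\rho/4}$ wherever $|\sigma|<1$. After applying the coarea formula, each of the four terms is therefore bounded by
$$Ce^{\rho/4}\sqrt{a_ha}+Ce^{-\rho/4}a\le Ce^{-\rho/4}(e^\rho a_h+a).$$
By (5),
$$\int_0^TE_Z(t)\,dt+\int_{\{0\le t\le T,\ \rho\ge Z\}}\sqrt{a_ha}\ \le\ CT^3e^{-Z/5}.\tag{7}$$

Suppose $E_Z(t)\le1/2$. On each component of $\gamma_t\cap\{\rho\ge Z\}$, either $\sigma\ge-1/2$ throughout or $\sigma\le1/2$ throughout. So either the downward or the upward variation of $z$ is at most twice that component's contribution to $E_Z(t)$.

Call a component a *crossing* if it joins the two ends of $\{\rho\ge Z\}$ in a neck. On any other component, the upward and downward variations agree. The length element is at most $|dz|+C(|d\hat p|+|e_h|)$. We conclude that the other components have total length at most $CE_Z(t)$. If there are $m$ crossings, we also get
$$\operatorname{length}(\gamma_t\cap\{Z\le\rho\le Z'\})\le2m(Z'-Z)+C\qquad\text{for all }Z'\ge Z.\tag{8}$$

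**Step 3: minimizing the number of crossings.** Call an integer $m\ge0$ *admissible* if, along some subsequence, there are bounded regular levels $t_n$ and a constant $C$ such that
$$\operatorname{length}(\gamma_{t_n}\cap\{\rho\le Z\})\le C+2mZ\qquad\text{for all }Z\ge0.\tag{9}$$

Some integer is admissible. Indeed, take $T=1$ and a large fixed $Z$ in (7). Together with (5), this gives $t_n\in(0,1)$ with $E_Z(t_n)\le1/2$ and with bounded length in $\{\rho\le Z+1\}$. The number of crossings is then bounded, and (8) applies.

Fix the least admissible $m$, with its subsequence and its levels $t_n$. Constants may now depend on these choices, but not on $T$.

**Step 4: an almost geodesic slice.** Let $T$ be large, and put $Z=(\log T)^2$ and $\eta=T^{-1/3}$. Let $\zeta(\rho)$ be the piecewise linear cutoff that equals one for $\rho\le Z$ and zero for $\rho\ge Z+1$. Put $F(t)=\int_{\gamma_t}\zeta\alpha\ge0$.

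By Stokes' theorem, $F(t_n)-F(t)$ is the integral of $\zeta\,d\alpha+d\zeta\wedge\alpha$ between the two levels. We have $|d\zeta\wedge\alpha|\le C\sqrt{a_ha}$, so by (7) the second term contributes at most one. With (9), this gives
$$F(t)\le C+2mZ\quad(t_n\le t\le T),\qquad \int_{t_n\le t\le T}\zeta\,d\alpha\le CZ.$$

Let $\mathcal X$ be the geodesic vector field, and put $\mathrm{dev}=|\dot\gamma-\alpha(\dot\gamma)\mathcal X|$ along slices. By (1) and Cauchy–Schwarz,
$$\int_{t_n}^Tdt\int_{\gamma_t}\zeta\,\mathrm{dev}\le C\Big(\int\zeta\,d\alpha\Big)^{1/2}\Big(\int_{t_n}^TF\,dt\Big)^{1/2}\le CZ\sqrt T.$$
Also, by (5), the integral of $|e_0\wedge dt|$ over the Seifert regions, for $t\le T$, tends to zero as $n\to\infty$. So for every large $n$ there is a regular level $t\in[t_n,T]$ whose slice $\gamma$ satisfies
$$E_{Z-1}(t)+\int_{\gamma\cap\{\rho\le Z\}}(\mathrm{dev}+|e_0|)\le\eta,\qquad \operatorname{length}(\gamma\cap\{\rho\le Z\})\le C+2mZ.\tag{10}$$
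Here $e_0$ is omitted on hyperbolic regions.

For fixed $T$, the number of crossings of $\{\rho\ge Z-1\}$ is bounded. Some value $m'$ therefore occurs for infinitely many $n$. By (8) and (10), $m'$ is admissible, so $m'\ge m$. Choose such an $n=n(T)$, large enough that $\operatorname{hol}(\gamma)$ is within $1/T$ of $-h_\infty$. This is possible by (6).

**Step 5: the limit $T\to\infty$.** Consider an end of a neck, with $z$ oriented so that $z=\rho\le Z$. There $\kappa_i=-1$, except that $\kappa_i=0$ in a Seifert fibre direction. Along $\gamma$, (3) gives
$$e_j=\hat p_j\alpha+O(\mathrm{dev}),\qquad d\hat p_3=\sum_{i=1,2}\kappa_i\hat p_i^2\,\alpha+O(\mathrm{dev}).\tag{11}$$

On a crossing, $\hat p$ varies by at most $\eta$, and $\int|e_h|\le\eta$. Apply (11) to a subarc traversing $\{Z-1\le\rho\le Z\}$. It follows that $|\hat p_h|=O(\eta)$, and that the sign of $\hat p_3$ is the direction of travel.

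Follow $\gamma$ forward from the end of a crossing. By (11), $\hat p_3\le-1+O(\eta)$ persists, and $z$ can increase by at most $O(\eta)$. So the curve cannot return to depth $Z$ before it reaches the thick part. As it is closed, it does reach the thick part. The same argument applies backward from the start of the crossing.

The crossings thus extend to $m'$ disjoint *strands*, each traversing a whole neck, on which $|\hat p_h|=O(\sqrt\eta)$. By (3) and (10), the integral of $|d\hat p|+|e_h|$ over the strands is $O(Z\sqrt\eta)$, which tends to zero. Hence the projection of $e_1$ to $\hat p^\perp$ is asymptotically parallel along them.

The strands have length at least $2m'Z$ in $\{\rho\le Z\}$. Since $m'\ge m$, (10) and Step 2 show that $m'=m$ for large $T$, and that **the rest of $\gamma$ has bounded length**. The rest consists of closed loops and of arcs joining the ends of strands.

First consider the loops contained in necks. Those meeting $\{\rho\ge Z\}$ have total length $O(\eta)$, by Step 2. On the others, (11) gives
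$$d\big((z-Z-1)\hat p_3\big)\ge\alpha-|e_0|-CZ\,\mathrm{dev}.$$
Integrating shows that their total length is $O(Z\eta)$. The connection forms on necks are bounded, so the total holonomy of all these loops tends to zero.

Every remaining component meets the thick part, and so lies at bounded depth in one region. On a hyperbolic region, it lies in a fixed compact part of the unit cotangent bundle. On a Seifert region with base $\Sigma$, project it to the unit sphere bundle of $T^*\Sigma\oplus\mathbb R$, and replace $\alpha$ by $\alpha-\hat p_0e_0$, which descends. By (10), this changes the total holonomy and the integral of $\alpha$ by $o(1)$.

In both cases we have curves in a fixed compact manifold, of bounded total length, with $|\alpha|\le1$ and $\operatorname{length}-\int\alpha\to0$.

A sufficiently short loop of length $\ell$ has $\int\alpha=O(\ell^2)\le\ell/2$ and holonomy $O(\ell^2)$. So short loops contribute nothing in the limit. The other components are bounded in number. By Arzelà–Ascoli, they subconverge to curves with $\operatorname{length}=\int\alpha$, and their holonomies converge.

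The limits are unit lifts of geodesics in the hyperbolic pieces or in the base surfaces. Each geodesic is either closed or perpendicular to the truncating horospheres at both ends. There are only countably many such geodesics. Let $\mathcal H$ be the group generated by their holonomies, measured for arcs relative to $e_1$ at the endpoints. Then $h_\infty\in\mathcal H$. ∎

## 4. Separating the summands

**Proposition 4.1.** *Let $L=M_1\#\cdots\#M_k\subset\mathbb C^3$ be a closed oriented Lagrangian, with $k\ge2$. Assume that each $M_i$ is aspherical, or is $S^3/\Gamma$ for a nontrivial finite group $\Gamma\subset SO(4)$ acting freely. After dilating $L$, there are an open ball $B\supset L$ and, for each aspherical $M_i$, an open disc bundle $U_i\subset T^*M_i$, with the following property.*

*Given any Thom forms $\Theta_i$ on $U_i$, there are constants $b_i$ and 2-forms $\widehat\Omega_i$ on $T^*M_i$ such that, for all small $s>0$, there is a connected 6-manifold $W$ with a nondegenerate 2-form $\omega_s$ satisfying:*

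1. *Outside compact sets, $(W,\omega_s)$ is $B$ with its standard form.*
2. *$W$ contains disjoint copies of the $\overline U_i$, on which $\omega_s=\omega+s\widehat\Omega_i$. On all of $W$, $d\omega_s=s\sum b_i\Theta_i$.*
3. *$c_1(W)=0$ in real cohomology.*
4. *For $d=2$ or $d=3$, the intersection pairing $H_d(W)\times H_{6-d}(W)\to\mathbb R$ is nonzero.*

It is essential that $B$ and the $U_i$ are chosen before the $\Theta_i$ and $s$.

### 4.1. The local model

Write points of $T^*S^2$ as $y=(e,\xi)$, with $|e|=1$ and $e\cdot\xi=0$. Put $\ell=|\xi|$. Let $\sigma_\phi$ be the Hamiltonian flow of $\ell$ away from the zero section; it rotates the plane spanned by $e$ and $\xi$ through the angle $\phi$. Let
$$\mathcal P=T^*\mathbb R\times T^*S^2\ni(t,\tau,y),\qquad \tau+i\ell=Re^{i\phi},\quad 0\le\phi\le\pi.$$

There is a symplectomorphism from $\{p\ne0\}\subset T^*\mathbb R^3$ onto $\mathcal P$, given by
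$$t=-\log|p|,\qquad \tau=p\cdot q,\qquad e=p/|p|,\qquad \xi=\tau e-|p|q.\tag{12}$$
Indeed, $\tau\,dt+\xi\cdot de=-q\cdot dp$. In these coordinates $R=|p||q|$, and $\phi$ is the angle between $p$ and $q$.

An oriented connected sum identifies two charts by $q\mapsto-q/|q|^2$. The cotangent lift of this map sends $p$ to $2(p\cdot q)q-|q|^2p$. In the coordinates (12), the lift is
$$G(t,\tau,y)=(-t-2\log R,\ -\tau,\ \sigma_{-2\phi}y),\qquad R>0.$$
Equivalently, $G$ is the time-one map of
$$H=2\tau\log R-2\tau-2\ell\phi,$$
followed by $\iota(t,\tau,y)=(-t,-\tau,y)$. This holds because $H_\tau=2\log R$ and $H_\ell=-2\phi$.

Let $\nu$ be the pullback of the area form of $S^2$ under $e$. The form $\omega+s\nu$ is symplectic on $\mathcal P$ for every $s$.

**Lemma 4.2.** *For $0<s\le1$ there are symplectomorphisms $G_s$ of $(\mathcal P,\omega+s\nu)$ with the following properties. They preserve $R$. They send $t$ to $-t+O(1)$ on $\{R\le2\}$, uniformly in $s$. As $s\to0$, they converge to $G$ in $C^\infty_{\rm loc}$ on $\{R>1/2\}$.*

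*Proof.* The rotation group acts on $(T^*S^2,\omega+s\nu)$ with moment map $e\times\xi-se$. Its norm $j_s=\sqrt{\ell^2+s^2}$ is smooth for $s>0$. The flow of $j_s$ is rotation about the moment vector at unit speed, so it is $2\pi$-periodic.

Let $\chi(\tau)$ be a smooth function equal to one for $\tau\le-1/8$ and zero for $\tau\ge0$. On $\{R\ge1/4\}$, the function $H+2\pi\chi\ell$ is smooth in $(\tau,\ell^2)$. Let $H'$ be a smooth function of $(\tau,\ell^2)$ that agrees with it on $\{R\ge1/2\}$. Define $G_s$ to be the time-one map of
$$H_s=H'-2\pi\chi(\tau)j_s$$
for $\omega+s\nu$, followed by $\iota$.

The flow preserves $\tau$ and $\ell$, and translates $t$ by $\partial_\tau H_s$. This gives the first two properties. Convergence is clear where $\ell>0$, and where $\chi$ vanishes locally. Near the remaining points of $\{R>1/2\}$ we have $\chi=1$. There the flows of $H'$ and $2\pi j_s$ commute, and the latter has time-one map the identity. The time-one map of $H'$ depends smoothly on $s$, including at $s=0$. ∎

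### 4.2. The linking class

Form the connected sum along a chain, using disjoint oriented charts $\{|q|<\rho_0\}$. Here $\rho_0$ is large compared with the bound in Lemma 4.2. Give each $M_i$, minus the centres of its charts, a metric equal to $|dq|^2/|q|^2$ in the charts. These metrics induce a metric on $L$.

Write $R$ for the norm of covectors. In a chart it equals $|p||q|$, so it extends continuously to $T^*M_i$. After dilating $L$, we may take $\{R\le2\}\subset T^*L$ to be a Weinstein neighbourhood of $L$.

Let $F$ denote an oriented fibre sphere of the unit cotangent bundle $S^*L$. By Alexander duality, there is a closed 2-form $\Xi$ on $\mathbb C^3\setminus L$ with $\int_F\Xi=4\pi$ that vanishes near infinity. Choose $B$ to contain the Weinstein neighbourhood and the closure of the support of $\Xi$.

Let $M_i^\circ\subset L$ be $M_i$ with the open unit balls of its charts removed.

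**Lemma 4.3.** *There is a closed 2-form $\Omega_i$ on $T^*M_i\setminus M_i$ that equals $\nu$ over the charts and is cohomologous to $\Xi$ on $S^*M_i^\circ$.*

*Proof.* Fix a chart and a constant unit covector $p_0$. The sphere $\{|q|=1\}$ separates $L$. Cap off the side containing $M_i^\circ$ with the ball $\{|q|\le1\}$. The resulting closed oriented 3-manifold has a nowhere zero 1-form that equals $p_0$ on the ball. Therefore the sphere $\{|q|=1,\ p=p_0\}$ bounds in $S^*L$, and $\Xi$ integrates to zero over it.

By Mayer–Vietoris, the class of $\Xi$ extends from $S^*M_i^\circ$ to $S^*M_i$. Over a chart this class is $[\nu]$, since both classes have integral $4\pi$ over $F$. We can therefore choose a representative equal to $\nu$ there. ∎

This lemma is where we use that the spheres of the decomposition separate $L$.

### 4.3. Gluing

Put $V_i=\{R<2\}\subset T^*M_i$. This set has one end for each chart, running along the cotangent fibre over its centre. In the coordinates (12), the end is $t\to-\infty$.

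For each pair of matched charts, truncate the first end to $\{t>-1\}$ and the second to $G_s(\{t<1\})$. Glue them by $G_s$ along $\{R<2,\ |t|<1\}$. Call the resulting manifold $V$. The forms $\omega+s\Omega_i$ glue to a closed form $\omega_s$ on $V\setminus\bigsqcup M_i$.

The bound in Lemma 4.2 is uniform in $s$. So there are fixed disc bundles $U_i$, for all $i$, whose closures lie in $\{R<1/2\}$ and avoid the gluing regions. For small $s$, the form $\omega_s$ is symplectic outside the $U_i$.

The shells $\{1\le R\le3/2\}$ in $T^*L$ and in $V$ are built from the same pieces, glued by $G$ and by $G_s$ respectively. Since $G_s^{-1}G\to\mathrm{id}$, we can interpolate between this map and the identity on $\{|t|\le1/2\}$, within each level of $R$. This identifies the two shells so that $\omega_s\to\omega$ in $C^\infty$.

Because $H^1(S^2\times S^2)=0$, the restriction $H^2(S^*L)\to\bigoplus H^2(S^*M_i^\circ)$ is injective. By Lemma 4.3, the difference $\omega_s-(\omega+s\Xi)$ is therefore exact on the shell. It tends to zero in $C^\infty$, so it has primitives that tend to zero in $C^1$. Cutting off these primitives glues $\{R\le3/2\}\subset V$ symplectically to $(B\setminus\{R<1\},\,\omega+s\Xi)$.

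It remains to define $\omega_s$ near the zero sections.

**Aspherical summands.** Cut off $\Omega_i$ near the zero section, inside $U_i$. The differential of the result has compact support in $U_i$. Since $H^3_c(U_i)=\mathbb R$, we can add a compactly supported 2-form to obtain $\widehat\Omega_i$ with $d\widehat\Omega_i=b_i\Theta_i$. On $U_i$ we use $\omega+s\widehat\Omega_i$, which is nondegenerate for small $s$.

**Spherical summands.** The map $(q,p)\mapsto|p|^{1/2}q-i|p|^{-1/2}p$ identifies $T^*S^3\setminus S^3$, symplectically and $SO(4)$-equivariantly, with $Q\setminus0$, where
$$Q=\{z\in\mathbb C^4:\textstyle\sum z_j^2=0\}.$$

The two rulings give maps $Q\setminus0\to\mathbb P^1$ with opposite nonzero degrees on $F$. Let $Q^+\to\mathbb P^1$ be the small resolution corresponding to the positive degree. The group $\Gamma$ acts on $Q^+$ and preserves a nowhere zero holomorphic 3-form.

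By [BKR, Thm. 1.2], the quotient of a smooth quasi-projective threefold by such an action has a projective crepant resolution. Let $\pi:\widetilde Q\to Q^+/\Gamma$ be this resolution. It is an isomorphism over $(Q\setminus0)/\Gamma$, and $c_1(\widetilde Q)=0$.

Choose a Kähler form $\kappa$ on $\widetilde Q$. Add a large multiple of the pullback of an area form on $\mathbb P^1/\Gamma\cong\mathbb P^1$, and rescale, so that $\int_F\kappa=4\pi$. Since $H^2(S^*M_i)=\mathbb R$, the forms $\kappa$ and $\Omega_i$ are then cohomologous on $T^*M_i\setminus M_i$.

Replace the zero section by the preimage of the vertex in $\widetilde Q$. We obtain a closed form $\widetilde\Omega_i$ that equals $\kappa$ on a neighbourhood $U'$ of this preimage, and equals $\Omega_i$ outside $U_i$.

Now replace the Kähler potential $|z|^2$ of $\omega$ by a convex nondecreasing function of $|z|^2$ that is constant near zero. Do this so that the potential changes only in a compact subset of $U'$. The resulting form $\omega'$ is smooth and semipositive on $\widetilde Q$. Hence $\omega'+s\widetilde\Omega_i$ is Kähler on $U'$, and symplectic elsewhere for small $s>0$.

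This defines $(W,\omega_s)$ and proves parts 1 and 2 of Proposition 4.1.

### 4.4. The topology of $W$

Let $V$ and $V_i$ now include the resolutions. The overlaps of the $V_i$ are homotopy equivalent to $S^2$. So $H_2(V)$ is spanned by the $H_2(V_i)$, and $H_1(S^*L)\to H_1(V)$ is an isomorphism. By Mayer–Vietoris, $H_2(W)$ is spanned by classes from the $V_i$ and from the exterior.

The first Chern class vanishes on each of these. On the exterior and on aspherical pieces, $\omega_s$ is close to the standard form. Spherical pieces retract to neighbourhoods in $\widetilde Q$ on which $\omega_s$ is Kähler. This proves part 3.

Suppose all summands are aspherical. Since $G_s$ preserves $\{R=0\}$, the cotangent fibres over the two centres joining $M_1$ to $M_2$ glue to a 3-sphere. It meets $M_1$ transversely in one point. This proves part 4 with $d=3$.

Suppose instead that some summand is $S^3/\Gamma$. A nontrivial element of $\Gamma$ fixes a point of the exceptional line in $Q^+$. Stabilizers lie in $SL_3(\mathbb C)$, so $Q^+/\Gamma$ is singular, and $\pi$ contracts some curve $C_0$.

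Let $D_0$ be an ample divisor on $\widetilde Q$. Quotient singularities are $\mathbb Q$-factorial, so $\pi^*\pi_*D_0-D_0$ is a $\mathbb Q$-divisor supported on the compact exceptional locus. Its intersection with $C_0$ is $-D_0\cdot C_0\ne0$. This proves part 4 with $d=2$. ∎

## 5. Proof of Theorem 1.1

Suppose that $L\subset\mathbb C^3$ is not prime and has no $S^1\times S^2$ summand. By the prime decomposition and geometrization, Proposition 4.1 applies. We will contradict its part 4.

### 5.1. Choices

Give $\mathbb P^1\times T^2\times T^2$ a product Kähler form so large that $\overline B$ embeds symplectically in
$$(\mathbb P^1\setminus\{0,1,\infty\})\times T^2\times\Delta,$$
where $\Delta\subset T^2$ is a closed disc. Let $E$ be the area of $\mathbb P^1$.

For each aspherical summand, apply Theorem B to $U_i$ with $A=4E$, obtaining $(J_i,\Theta_i,c_i)$. Then choose $s$ in Proposition 4.1 so small that
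$$s\sum|b_i|<E,\qquad \omega_s\ge\tfrac12\omega\ \text{ on }J_i\text{-complex lines over }\overline U_i.$$
Replace $B$ by $W$ to obtain a closed manifold $X$. Put $D_z=\{z\}\times T^4$ for $z=0,1,\infty$.

Choose an $\omega_s$-tame $J$ that is the product structure outside $W$, equals $J_i$ on $\overline U_i$, and is otherwise generic.

No nonconstant sphere lies in $\overline U_i$, because $J_i$ is tamed by an exact form. So each nonconstant sphere either meets the open set where $J$ is perturbed, or lies outside $W$ and covers a product fibre. Product fibres are regular, and their evaluation map is a local diffeomorphism.

The usual transversality arguments [MS, Chs. 3 and 6] therefore apply to simple spheres and to incidences between two distinct simple spheres. They do not use closedness of the taming form. Perturbing on an open set that a curve meets is enough, because an element of the cokernel that vanishes there vanishes identically.

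By part 3 of Proposition 4.1, every sphere satisfies $c_1(u)=2\,u\cdot D_0$. This is nonnegative by positivity of intersections. We obtain the following.

- The maps $u:\mathbb P^1\to X$ with $u\cdot D_0=1$, normalized by $u(z)\in D_z$ for $z=0,1,\infty$, form an oriented 4-manifold $\mathcal M^*$.
- The simple spheres with $u\cdot D_0=0$ are isolated, hence countable. Let $\mathcal S\subset X$ be the union of their images.
- The pairs $(u,z)\in\mathcal M^*\times\mathbb P^1$ with $u(z)\in\mathcal S$ form the image of a 2-manifold $\mathcal B$.

### 5.2. A compact moduli space

Consider stable genus-zero maps $u$ with $u\cdot D_0=1$ and $\int u^*\omega_s\le2E$. They form a compact space, because Gromov compactness needs only an area bound [IS, Thm. 1.1].

The part of such a map in $U_i$ has $\omega$-area at most $4E$. By Theorem B, its invariant $h_i(u)$ has a unique lift $\tilde h_i(u)\in(c_i-1,c_i)$. Define
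$$\mathcal E(u)=\int u^*\omega_s-s\sum b_i\tilde h_i(u).$$

**Lemma 5.1.** *The function $\mathcal E$ is locally constant.*

*Proof.* Suppose $u_n\to u$. Then $u_n-u$ bounds a 3-chain $Y_n$ whose volume tends to zero. To construct it, interpolate geodesically away from the nodes and cone off near them, where areas and diameters are small.

We have $h_i(u_n)-h_i(u)=\int_{Y_n}\Theta_i$ modulo $\mathbb Z$. The integral tends to zero and $h_i(u)\neq c_i$. So for large $n$ the same equality holds for the lifts. Stokes' theorem and the identity $d\omega_s=s\sum b_i\Theta_i$ now give $\mathcal E(u_n)=\mathcal E(u)$. ∎

Put $\overline{\mathcal M}=\{\mathcal E=E\}$. This set is compact. Its elements have area at most $E+s\sum|b_i|<2E$, so it is also open in the space of all stable maps. Its elements without bubbles form an open subset $\mathcal M\subset\mathcal M^*$.

Every other element has one main component in $\mathcal M^*$, and bubbles in $\mathcal S$. The bubbles miss the divisors $D_z$. So a sequence in $\mathcal M$ subconverges, in the given parametrization, to its main component away from finitely many bubble points. None of these points is $0$, $1$ or $\infty$.

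The images of the elements with bubbles form a compact set. It is covered by $\mathcal S$ and an image of $\mathcal B\times\mathbb P^1$, so its complement is connected. Over this complement, the map $\operatorname{ev}:\mathcal M\times\mathbb P^1\to X$ is proper and has a well-defined degree.

**Lemma 5.2.** *This degree is $\pm1$.*

*Proof.* Extend the projection to the last factor to a continuous map $f:X\to T^2$ with $f(W)\subset\Delta$. Put $O=f^{-1}(T^2\setminus\Delta)$.

For a holomorphic sphere $u$, the map $f\circ u$ has degree zero and is holomorphic on $u^{-1}(O)$. It is therefore locally constant there, since otherwise a regular value would have positive degree. So a nonconstant sphere meeting $O$ lies in $O$ and covers a product fibre.

The only stable map with $u\cdot D_0=1$ through a point of $O$ is thus the product fibre. It has area $E$ and misses the $U_i$, so it belongs to $\mathcal M$. ∎

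### 5.3. The intersection pairing vanishes

Let $d\in\{2,3\}$. Let $f_1:Z_1\to W$ and $f_2:Z_2\to W$ be smooth maps from closed oriented manifolds of dimensions $d$ and $6-d$. By Thom's theorem, such maps span the real homology.

Perturb them independently and generically. We may then assume transversality in each of the countably many fibre products below. In particular, $f_1$ misses $\mathcal S$, and so does $f_2$ when $d=3$.

Consider
$$\mathcal N=\{(u,z,t,x_1,x_2)\in\mathcal M\times\mathbb C\times[0,1]\times Z_1\times Z_2:\ u(z)=f_1(x_1),\ u(tz)=f_2(x_2)\}.$$
It is an oriented manifold of dimension $4+2+1+6-12=1$. It has no points with $t=0$, because $u(0)\in D_0$. By Lemma 5.2, its boundary at $t=1$ has signed count $\pm[Z_1]\cdot[Z_2]$.

We claim that $\mathcal N$ is compact. Along a sequence in $\mathcal N$, the points $z$ stay bounded, because there is no bubbling at $\infty$ and $D_\infty$ misses $\overline W$. Pass to a subsequence along which all the data converge. Suppose the limit has bubbles, and let $u$ be its main component.

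Since $f_1$ misses $\mathcal S$, the limit $z$ is not a bubble point, and $u(z)=f_1(x_1)$. There are two cases.

- **$tz$ is not a bubble point.** Then $u(tz)=f_2(x_2)$. The limit satisfies the equations of $\mathcal N$, with $u$ in the two-dimensional family parametrized by $\mathcal B$. The solution space has dimension $-1$, so it is empty.
- **$tz$ is a bubble point.** Then $f_2(x_2)\in\mathcal S$, so $d=2$. Also $t>0$, and $(u,tz)$ is in the image of $\mathcal B$. The triples $(u,z,t)$ of this kind form a three-dimensional family. The equation $u(z)=f_1(x_1)$ then has a solution space of dimension $3+2-6=-1$, which is again empty.

So $\mathcal N$ is compact, and $[Z_1]\cdot[Z_2]=0$. This contradicts part 4 of Proposition 4.1, and proves Theorem 1.1 and Theorem A. ∎
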